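\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\Lf}{L_{\mathrm{f}}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\wick}[2]{{:}\phi^{#1}{:}(#2)}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
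\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Brownian Motion of a Heavy Charge in Nonrelativistic Quantum Electrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nonrelativistic particle of spin $1/2$ is minimally coupled to the quantized Maxwell field in three dimensions, and the field starts in the Planck state. The charge, the temperature and the smooth ultraviolet cutoff are arbitrary and fixed. There is no infrared cutoff and no dipole approximation. The mass $m=\epsi^{-2}$ tends to infinity.

We prove that on the time scale $m^{3}$ the position and the momentum follow the Langevin (Ornstein--Uhlenbeck) process, with an error $\Or(m^{-1})$. The friction coefficient is the Thomson drag and satisfies Einstein's relation. Without external potential the error bound is uniform up to times $m^{\nu}$, for every $\nu$. On all these time scales the momentum therefore relaxes to the Maxwell distribution and the position performs a Brownian motion with an explicit diffusion constant.

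The proof dresses the observables of the particle by quadratic forms in the incoming radiation, and controls them by an exponentially weighted photon number.
\end{abstract}

\section{Introduction}

A free charge in blackbody radiation is expected to perform a Brownian motion. The photons it scatters give it random kicks, and the Doppler effect produces a friction force. Einstein and Hopf \cite{EiHo} introduced this picture for a resonator, and Pauli \cite{Pa} studied the equilibrium between radiation and free electrons. The usual derivations, see \cite{SiMi} and the references there, compute the momentum transfer to lowest order and assume that successive collisions are uncorrelated. The aim of this paper is to deduce the Brownian motion from the unitary dynamics of nonrelativistic quantum electrodynamics.

We use Heaviside--Lorentz units with $\hbar=c=1$. The particle has the charge distribution $e\varphi$, with $e\neq0$. We assume that $\varphi$ is real, radial and smooth, that $\int\varphi=1$, and that
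\begin{equation}\label{formfactor}
\sup_{x\in\R^{3}}\E^{a\abs{x}}\abs{\partial^{\alpha}\varphi(x)}<\infty\qquad\text{for all } a>0 \text{ and all }\alpha .
\end{equation}
Compactly supported and Gaussian form factors are allowed. We regard the Fourier transform $\hat\varphi$ as an even function of one variable. Since $\hat\varphi(0)=(2\pi)^{-3/2}$, there is no infrared cutoff. The Pauli--Fierz Hamiltonian in the Coulomb gauge is (\cite{Sp}, chapter 13)
\begin{equation}\label{pf}
H=\frac{1}{2m}\big[\sigma\cdot(-\I\nabla_{x}-eA(x))\big]^{2}+H_{\mathrm f},
\end{equation}
where $A$ is the transverse vector potential smeared with $\varphi$. Initially the field is in the Planck state at inverse temperature $\beta\in(0,\infty)$. This is the centered quasifree state in which the freely evolving field has the covariance
\begin{equation}\label{covariance}
\av{A_{i}(x,t)A_{j}(0,0)}=\int_{S^{2}}dn\int_{\R}d\omega\,S(\omega)P_{ij}(n)\,\E^{-\I\omega(t-n\cdot x)},
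\end{equation}
where
\[
S(\omega):=\frac{\omega\,\hat\varphi(\omega)^{2}}{2(1-\E^{-\beta\omega})},\qquad P(n):=1-n\otimes n .
\]
As usual at positive temperature, we work in the representation generated by this state. The state is then a vector $\Omega$, and $H_{\mathrm f}$ is replaced by the Liouvillean $\Lf$ of the free field. Section \ref{preliminary} gives the details.

\subsection{The limit $m\to\infty$ at zero temperature}

Put $m=\epsi^{-2}$ and $u:=-\I\epsi\nabla_{x}$. The first term of \eqref{pf} becomes
\begin{equation}\label{hone}
H_{1}=\tfrac12\abs{u}^{2}+W,\qquad W:=-\epsi e\,A\cdot u+\tfrac12\epsi^{2}e^{2}A^{2}-\tfrac12\epsi^{2}e\,\sigma\cdot B,
\end{equation}
with $B=\nabla\times A$. Tenuta \cite{Te} studied this limit for $N$ charges of bounded kinetic energy and finitely many photons, following the treatment of the Nelson model by Tenuta and Teufel \cite{TeTe}. Over times of order $\epsi^{-1}$ the dressed particles decouple from the real photons and move under the Coulomb and Darwin interactions. The scattering of real photons by the $A^{2}$ term is there one of the errors, and the bounds grow with the number of photons.

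At positive photon density this scattering is what governs the motion for long times. The method of \cite{Te} does not reach that regime. The number of photons is infinite, and the generator of the dressing transformation diverges in the infrared like a power instead of a logarithm.

\subsection{The limit $m\to\infty$ in blackbody radiation}

The Thomson cross section is of order $m^{-2}$, a thermal photon transfers a momentum of order one, and the thermal momentum of the particle is of order $m^{1/2}$. The momentum should therefore relax after about $m$ collisions, that is, in a time $m^{3}=\epsi^{-6}$. Meanwhile the particle travels a distance $\epsi^{-5}$. We introduce the macroscopic position and the generator
\begin{equation}\label{liouvillean}
X:=\epsi^{5}x,\qquad L:=\Lf+H_{1}+V(X).
\end{equation}
The external potential $V$ is real, smooth, and bounded together with all its derivatives. The state at the macroscopic time $t$ is
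\[
\Psi(t):=\E^{-\I tL/\epsi^{6}}\,\psi^{\epsi}\otimes\Omega .
\]
The only assumption on the unit vectors $\psi^{\epsi}\in L^{2}(\R^{3};\C^{2})$ is that the kinetic energy has bounded moments,
\begin{equation}\label{initial}
\sup_{0<\epsi\le1}\norm{\abs{u}^{d}\psi^{\epsi}}<\infty\qquad\text{for every } d .
\end{equation}

For $\zeta=(\xi,\eta)\in\R^{6}$ and a Schwartz function $f(z)=\int d\zeta\,\tilde f(\zeta)\E^{\I\zeta\cdot z}$ on phase space we put
\[
E(\zeta):=\E^{\I\eta\cdot u}\E^{\I\xi\cdot X},\qquad \mathrm{Op}(f):=\int d\zeta\,\tilde f(\zeta)E(\zeta).
\]
Since $[X_{i},u_{j}]=\I\epsi^{6}\delta_{ij}$, the choice of ordering is immaterial.

The effective dynamics is the Langevin process $Z_{t}=(X_{t},U_{t})$,
\begin{equation}\label{langevin}
dX_{t}=U_{t}\,dt,\qquad dU_{t}=-\nabla V(X_{t})\,dt-\gamma U_{t}\,dt+\sqrt{2D}\,d\mathsf{B}_{t},
\end{equation}
where $\mathsf B$ is a standard Brownian motion in $\R^3$ and
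\begin{equation}\label{coefficients}
D:=\frac{8\pi^{3}e^{4}}{9}\int_{0}^{\infty}d\omega\,\frac{\omega^{4}\,\hat\varphi(\omega)^{4}}{\sinh^{2}(\beta\omega/2)}>0,\qquad \gamma:=\beta D .
\end{equation}
We give $Z_{0}$ the Husimi distribution of $\psi^{\epsi}$ in the variables $(X,u)$. All we use of it is that
\begin{equation}\label{husimi}
\mathbb{E}\,\E^{\I\zeta\cdot Z_{0}}=\av{\psi^{\epsi},E(\zeta)\psi^{\epsi}}+\Or(\epsi^{6}\abs{\zeta}^{2}).
\end{equation}

\begin{theorem*}[see theorem \ref{kramers}]
For every Schwartz function $f$ and every $t_{0}<\infty$,
\[
\sup_{0\le t\le t_{0}}\big|\av{\Psi(t),\mathrm{Op}(f)\Psi(t)}-\mathbb{E}f(Z_{t})\big|=\Or(\epsi^{2}).
\]
\end{theorem*}

For a free charge the error does not grow on any polynomial time scale.

\begin{theorem*}[see theorem \ref{process}]
Let $V=0$. For all $\nu,R<\infty$,
\[
\sup_{0\le t\le\epsi^{-\nu}}\ \sup_{\abs{\zeta}\le R}\big|\av{\Psi(t),E(\zeta)\Psi(t)}-\mathbb{E}\,\E^{\I\zeta\cdot Z_{t}}\big|=\Or(\epsi^{2}).
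\]
The same bound holds for the time ordered correlations at several times.
\end{theorem*}

\begin{corollary*}[see corollary \ref{brownian}]
Let $V=0$, let the initial distributions of $X$ be tight, and let $\lambda=\lambda(\epsi)\to\infty$ with $\lambda\le\epsi^{-\nu}$. At the time $\lambda t$, $t>0$, the distribution of $u$ converges to the Maxwellian at inverse temperature $\beta$. The distribution of $\lambda^{-1/2}X$ converges to the centered Gaussian with covariance $2t(\beta\gamma)^{-1}\delta_{ij}$.
\end{corollary*}

\begin{remark}
In the original units the friction rate is $\Gamma_{\mathrm{fr}}=\gamma m^{-3}$ and the spatial diffusion constant is $(\beta m\Gamma_{\mathrm{fr}})^{-1}$. If the charge is much smaller than the thermal wavelength, $\hat\varphi$ can be replaced by $(2\pi)^{-3/2}$ in \eqref{coefficients}. This gives
\[
\Gamma_{\mathrm{fr}}=\frac43\,\frac{\sigma_{\mathrm T}\,\mathcal{E}}{m},\qquad \sigma_{\mathrm T}=\frac{e^{4}}{6\pi m^{2}},\qquad \mathcal{E}=\frac{\pi^{2}}{15\beta^{4}},
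\]
the Thomson drag in radiation of energy density $\mathcal E$. The corresponding value of $D$ agrees with the one computed in \cite{SiMi}.
\end{remark}

\begin{remark}
We do not treat the limit $t\to\infty$ at fixed mass. It would require an analysis of the rare excursions in which the nonrelativistic particle reaches the speed of light. We show only that they can be neglected for polynomially long times.
\end{remark}

In classical mechanics, the Ornstein--Uhlenbeck limit for a heavy particle in an ideal gas is due to Holley \cite{Ho} and to D\"urr, Goldstein and Lebowitz \cite{DGL}. Quantum Langevin and Fokker--Planck equations have been derived for oscillator baths coupled linearly to the position \cite{FKM}, \cite{SDLL}, \cite{CEFM}. For a charge that linearization is the dipole approximation, in which the canonical momentum of a free particle is conserved and the drag is absent. For a translation invariant coupling to phonons, Erd\H{o}s \cite{Er} derived the linear Boltzmann equation on the time scale of finitely many collisions. For a random potential, Erd\H{o}s, Salmhofer and Yau \cite{ESY} proved diffusion on a scale which is longer by a small power of the coupling.

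The closest results are those of De Roeck and Fr\"ohlich \cite{DeFr} and De Roeck and Kupiainen \cite{DeKu}. They prove diffusion as $t\to\infty$ at fixed parameters, and in this respect they are stronger than ours. They concern a heavy, weakly coupled lattice particle whose momentum is randomized by transitions between internal levels. They also need field correlations which are integrable in time, uniformly in space. This excludes photons in three dimensions, whose correlations decay like $t^{-1}$ on the light cone, a case which \cite{DeKu} singles out as a challenge. We know of no earlier derivation of the Langevin process or of diffusion from \eqref{pf}.

Several of our tools are known. Correctors are the basis of the perturbed test function method \cite{PSV}. The representation of the thermal field by translations, and the use of analyticity in the frequency, come from Jak\v{s}i\'c and Pillet \cite{JaPi}. Second quantized functions of the photon position are standard propagation observables \cite{DeGe}. The local dressing in lemma \ref{localdressing} is the Heisenberg picture counterpart of the one in \cite{Te}, \cite{TeTe}. To deduce the friction from the noise and the equilibrium distribution is Einstein's argument. What we add is a class of quadratic forms on which the free Heisenberg derivative is invertible, and a bound, uniform in time, on the weighted photon number which controls these forms. The weight moves with the particle, so the slow decay on the light cone never enters.

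Section \ref{preliminary} completes the description of the model. Section \ref{dressing} constructs the dressed observables, and section \ref{generator} computes their time derivative. Section \ref{stopped} contains the a priori bounds, and section \ref{effective} the main results. Appendix \ref{appendix} constructs the invariant functional used in section \ref{generator}.

\section{Preliminary facts}\label{preliminary}

Constants $c,C>0$ may depend on $e,\beta,\varphi,V$ and on indices which have been fixed. They do not depend on $\epsi$, which is always assumed small enough. Repeated vector indices are summed.

\subsection{Fock space and thermal field operator}

Let $\mathfrak h$ be the space of $f\in L^{2}(\R\times S^{2},ds\,dn;\C^{3})$ with $n\cdot f(s,n)=0$. Let $\mathscr F$ be the symmetric Fock space over $\mathfrak h$, with vacuum $\Omega$, and let $\HH:=L^{2}(\R^{3};\C^{2})\otimes\mathscr F$. We put
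\[
\hat f(\omega):=(2\pi)^{-1/2}\int ds\,\E^{\I\omega s}f(s),\qquad \omega=\I\partial_{s},\qquad \Lf:=\dG(\omega).
\]
The creation and annihilation operators in the frame of the particle are
\[
b^{\sharp}(f):=a^{\sharp}(f_{x}),\qquad f_{x}(s,n):=f(s+n\cdot x,n).
\]
The free evolution moves excitations towards negative $s$ with unit speed. Those with $s+n\cdot x>0$ are incoming, and the others have already passed the particle.

Let $H^{\infty}$ be the intersection of the Sobolev spaces in the variable $s$, with no regularity required in $n$. Fix $\kappa:=\pi/\beta$ and define
\[
\TT:=\{h:\ \E^{as}h\in H^{\infty}\ \ \forall a\in\R\},\qquad \TT_{+}:=\{f:\ \E^{as}f\in H^{\infty}\ \ \forall a\ge-\kappa\}.
\]
We use the following square root of the Planck factor, in which $\Gamma$ is Euler's function:
\begin{equation}\label{theta}
\vartheta(\omega):=\frac{\E^{\beta\omega/4}}{\sqrt{2\beta}}\,\Gamma\Big(1+\frac{\I\beta\omega}{2\pi}\Big),\qquad \abs{\vartheta(\omega)}^{2}=\frac{\omega}{2(1-\E^{-\beta\omega})}\quad(\omega\in\R).
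\end{equation}
The function $\vartheta$ is analytic for $\operatorname{Im}\omega<2\kappa$. By Stirling's formula it is polynomially bounded in every closed horizontal strip of this half plane. The Fourier transform of $\E^{as}f$ is $\hat f(\omega-\I a)$. Hence the multiplier $\vartheta$ acts continuously on $\E^{-as}H^{\infty}$ for every $a\ge-\kappa$, and $\vartheta\TT\subset\TT_{+}$.

For $h\in\TT$ the field operator is
\[
\phi(h):=b^{*}(\vartheta h)+b(\vartheta\bar h).
\]
It is linear in $h$, and
\begin{equation}\label{fieldrules}
\I[\Lf,\phi(h)]=-\phi(\partial_{s}h),\qquad [u_{i},\phi(h)]=-\I\epsi\,\partial_{i}\phi(h),\qquad \partial_{i}\phi(h)=\phi(n_{i}\partial_{s}h),
\end{equation}
where $\partial_{i}=\partial/\partial x_{i}$. Let $\hat h_{j}(\omega,n)$ be the $j$th column of $\hat\varphi(\omega)P(n)$. Then $h_{j}$ is real, and $h_{j}\in\TT$ by \eqref{formfactor}. We define
\[
A_{j}:=\phi(h_{j}).
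\]
By \eqref{theta} this field has the covariance \eqref{covariance} in the state $\Omega$. This is the Araki--Woods representation in the form used in \cite{JaPi}, up to the phase of $\vartheta$. The phase affects no expectation value. We have chosen it so that $\vartheta h$ decays faster than any exponential on the incoming side.

\subsection{Weighted photon number and the Pauli--Fierz Liouvillean}

Define
\[
N_{\kappa}:=\dG\big(\E^{2\kappa(s+n\cdot x)}\big),\qquad \rho:=(1+N_{\kappa})^{1/2},\qquad \Lambda:=\abs{u}^{2}+\rho^{2}.
\]
The basic property of $N_\kappa$ is that it decays under the free evolution:
\begin{equation}\label{decay}
\E^{\I t\Lf}N_{\kappa}\E^{-\I t\Lf}=\E^{-2\kappa t}N_{\kappa}.
\end{equation}
For $d\in\mathbb Z$, let $\HH_{d}$ be the scale of spaces with the norms $\norm{\Psi}_{d}:=\norm{\Lambda^{d/2}\Psi}$, and let $\HH_{\infty}:=\bigcap_{d}\HH_{d}$.

\begin{lemma}\label{scale}
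The following statements hold uniformly in $\epsi\le1$.
\begin{enumerate}
\item For $d\ge0$ the quantities $\norm{\Psi}_{d}^{2}$, $\ \sum_{a+\abs{\alpha}\le d}\norm{\rho^{a}u^{\alpha}\Psi}^{2}\ $ and $\ \norm{\abs{u}^{d}\Psi}^{2}+\norm{\rho^{d}\Psi}^{2}$ are equivalent.
\item Let $T$ be a noncommutative polynomial of degree $d$ in $\abs{u}^{2}$ and $\rho^{2}$. Suppose that its leading part, read with commuting variables, is $\sum_{j}c_{j}\abs{u}^{2j}\rho^{2(d-j)}$, where $c_{j}\ge0$ and $c_{0}c_{d}>0$. Then
\[
\re\av{\Psi,T\Psi}\ge c\norm{\Psi}_{d}^{2}-C\norm{\Psi}^{2}.
\]
\item For $f\in\TT_{+}$ and $a\in\mathbb Z$, the operator $\rho^{a}b^{\sharp}(f)\rho^{-a-1}$ is bounded. The operators $u_{i}$, $\rho$ and $b^{\sharp}(f)$ are bounded from $\HH_{d+1}$ to $\HH_{d}$.
\item The operators $V(X)$ and $E(\zeta)$, $\abs{\zeta}\le\epsi^{-1}$, are bounded on $\HH_{d}$, and $\E^{\I t\Lf}$ is a strongly continuous group on $\HH_{d}$.
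\end{enumerate}
\end{lemma}

\begin{proof}
Fix the number of excitations and their coordinates. Then $\Lambda$ is the Schr\"odinger operator $-\epsi^{2}\Delta+\rho(x)^{2}$, and $\abs{\partial^{\alpha}\rho}\le C_{\alpha}\rho$ with constants independent of what was fixed. All powers of a Schr\"odinger operator with smooth positive potential are essentially self-adjoint on $C_{0}^{\infty}$ \cite{Ch}, so we may compute on this space.

Denote the second quantity in point 1 by $[\Psi]_{d}^{2}$. Reordering a product of factors $u_{i}$ and $\rho$ produces shorter products, with coefficients which are bounded together with their derivatives. Hence, for $T$ as in point 2,
\begin{equation}\label{garding}
\av{\Psi,T\Psi}=\sum_{j}c_{j}\sum_{i_{1},\dots,i_{j}}\norm{\rho^{d-j}u_{i_{1}}\cdots u_{i_{j}}\Psi}^{2}+\Or([\Psi]_{d}[\Psi]_{d-1}).
\end{equation}
With $T=\Lambda^{d}$ and induction on $d$ this gives the first equivalence. For the second, localize $x$ with a partition of unity on the unit scale. On each piece $\rho$ is comparable to a constant, and Young's inequality in Fourier space applies. Point 2 follows from point 1, from \eqref{garding}, and from interpolation of $\norm{\Psi}_{d-1}$ between $\norm{\Psi}_{d}$ and $\norm{\Psi}$.

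By the Cauchy--Schwarz inequality, $\norm{b(f)\Psi}\le\norm{\E^{-\kappa s}f}\,\norm{N_{\kappa}^{1/2}\Psi}$. The commutation relations then bound $b^{*}(f)\rho^{-1}$ as well. Commuting $b^{\sharp}(f)$ with $\rho^{2}$ or $u_{i}$ replaces $f$ by a multiple of $\E^{2\kappa s}f$ or $n_{i}\partial_{s}f$, which is again in $\TT_{+}$. This proves the first claim of point 3 for even $a\geq0$. Interpolation, duality and point 1 give the rest.

The operator $E(\zeta)$ translates $x$ and $u$ by at most one. Point 4 therefore follows from point 1 and \eqref{decay}.
\end{proof}

We write $v:=u-\epsi eA$, so that $H_{1}=\frac12v^{2}-\frac12\epsi^{2}e\,\sigma\cdot B$. The velocity of the particle is $\epsi v$.

\begin{proposition}
For small $\epsi$, the operator $L$ is essentially self-adjoint on $\HH_{2}\cap D(\Lf)$.
\end{proposition}

\begin{proof}
We may omit the bounded term $V$. Let $M_{\mathrm f}:=\dG(1+\abs{\omega})$. By the Kato--Rellich theorem, $\mathcal N:=H_{1}+M_{\mathrm f}+2$ is self-adjoint on $D(\abs{u}^{2}+M_{\mathrm f})$, and $\mathcal N\ge c(v^{2}+M_{\mathrm f})+1$. The operator $L$ is $\mathcal N$-bounded. The commutator $[L,\mathcal N]=[H_{1},M_{\mathrm f}-\Lf]$ is a sum of terms containing one creation or annihilation operator and at most one $v_{i}$. It is therefore form bounded by $\mathcal N$.

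By Nelson's commutator theorem (\cite{ReSi}, theorem X.37), $L$ is essentially self-adjoint on every core of $\mathcal N$. The vectors with finitely many excitations which are smooth and compactly supported in $x$ and $s$ form such a core. They lie in $\HH_{2}\cap D(\Lf)$, where $L$ is symmetric.
\end{proof}

\section{Construction of the dressed observables}\label{dressing}

\subsection{The formal procedure}

This subsection only motivates the definitions. Put
\[
\LL:=\I[\Lf+H_{1},\,\cdot\,]=\LL_{0}+\LL',\qquad \LL_{0}:=\I[\Lf,\,\cdot\,].
\]
For a function $f(u)$, the derivative $\LL f$ contains field operators at order $\epsi^{2}$. This is far too large to be integrated over a time $\epsi^{-6}$. We want to add to $f$ a small correction whose derivative cancels these terms, and this requires inverting $\LL_{0}$.

The natural inverse is $-\int_{0}^{\infty}dt\,\E^{t\LL_{0}}$. In general the result is not an operator, because the variance of a time integrated force grows linearly. This growth is the noise in \eqref{langevin}. However, the integration spreads a test function only over the incoming side, where $N_{\kappa}$ has an exponentially large weight. The result is thus a quadratic form which is bounded by a power of $\rho$.

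\subsection{Rigorous definition}

Let $\PP$ be the algebra of polynomials in $u$ with values in the $2\times2$ matrices. We call an operator \emph{local} if it belongs to the algebra generated by $\PP$ and the $\phi(h)$, $h\in\TT$. By Wick's theorem and \eqref{fieldrules}, a local operator is a finite sum of terms
\begin{equation}\label{monomial}
\wick{r}{w}\,f(u),\qquad f\in\PP .
\end{equation}
Here $w$ is a symmetric element of the algebraic tensor product $\TT^{\otimes r}$, and $\wick{r}{h_{1}\otimes\dots\otimes h_{r}}$ is the normal ordered product of the $\phi(h_{a})$. The operator determines the kernels, because $\vartheta$ has no zeros.

We now allow the larger class of symmetric kernels
\[
\mathcal W_{r}:=\big\{w:\ \E^{-\kappa(s_{1}+\dots+s_{r})}w\in H^{\infty}\big\},\qquad\mathcal W_0:=\C,
\]
with its Fr\'echet topology. Let $\MM:=\bigoplus_{r}\mathcal W_{r}\otimes\PP$ (finite sums). We write its elements as in \eqref{monomial}, and denote by $\Pi:\MM\to\PP$ the projection on $r=0$. The local elements are dense in each summand.

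\begin{lemma}\label{forms}
\begin{enumerate}
\item Every element of $\MM$ defines a form on $\HH_{\infty}$. If $\deg f\le a+a'$, with integers $a,a'\ge0$, then
\begin{equation}\label{formbound}
\abs{\av{\Phi,\wick{r}{w}f(u)\Psi}}\le C(w)\,\norm{\Phi}_{a+r}\norm{\Psi}_{a'+r},
\end{equation}
where $C(w)$ is a continuous seminorm on $\mathcal W_{r}$.
\item The map $\LL$, and left and right multiplication by a local operator, extend continuously to $\MM$. They depend polynomially on $\epsi$, and $\LL'=\Or(\epsi)$. The map $\LL'$ raises $r$ and $\deg f$ by at most two. The Leibniz rule holds for products with at most one nonlocal factor.
\item The map $\RR:=-\int_{0}^{\infty}dt\,\E^{t\LL_{0}}(1-\Pi)$ is continuous on $\MM$, and
\[
\RR\LL_{0}=\LL_{0}\RR=1-\Pi,\qquad \Pi\RR=\RR\Pi=\Pi\LL_{0}=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The expression $\wick{r}{w}$ is a sum of normal ordered monomials with $j$ creation and $r-j$ annihilation operators. Their kernels $w'$ are obtained by applying to each variable of $w$ the map $h\mapsto\vartheta h$ or $h\mapsto\overline{\vartheta\bar h}$. Both maps are continuous on $\E^{\kappa s}H^{\infty}$. The Cauchy--Schwarz inequality bounds the matrix element of such a monomial by
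\[
\norm{\E^{-\kappa\sum_l s_{l}}w'}_{L^{2}}\,\norm{N_{\kappa}^{j/2}\Phi}\,\norm{N_{\kappa}^{(r-j)/2}\Psi}.
\]
A commutator with $u_{i}$ replaces $w$ by $-\I\epsi\sum_{l}(n_{l})_{i}\,\partial_{s_{l}}w$. We can thus move up to $a$ factors $u_{i}$ to the left, which gives \eqref{formbound}.

Multiplication by $\phi(h)$ produces a tensor product and contractions. A contraction pairs an element of $\vartheta\TT\subset\E^{-\kappa s}L^{2}$ with a variable in $\E^{\kappa s}L^{2}$, so it is continuous. The map $\LL_{0}$ acts on kernels as $-\sum_{l}\partial_{s_{l}}$. Every term of $\LL'$ contains a factor $\epsi$, from $W$ or from a commutator with $u$. Point 2 follows, the identities being extended from the local elements by density.

Finally, $\E^{t\LL_{0}}$ translates every variable of $w$ by $t$. This multiplies each Sobolev norm of $\E^{-\kappa\sum_l s_{l}}w$ by $\E^{-r\kappa t}$, which proves point 3.
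\end{proof}

To include the position, note that
\begin{equation}\label{twisted}
\LL(F\E^{\I\xi\cdot X})=(\LL^{\xi}F)\,\E^{\I\xi\cdot X},\qquad \LL^{\xi}F:=\LL F+\I F\big(\epsi^{6}\xi\cdot v-\tfrac12\epsi^{12}\abs{\xi}^{2}\big).
\end{equation}
We also allow coefficients $f\in\PP\E^{\I\eta\cdot u}$ in \eqref{monomial}. They are moved to the right by
\begin{equation}\label{taylor}
f(u)\phi(h)\sim\sum_{\alpha}\frac{(-\I\epsi)^{\abs{\alpha}}}{\alpha!}\,\big(\partial_{x}^{\alpha}\phi(h)\big)\,(\partial^{\alpha}f)(u).
\end{equation}
For a polynomial the sum is finite and exact. For $\E^{\I\eta\cdot u}$ it is the Taylor expansion of $h(s+\epsi n\cdot\eta,n)$ in $\TT$.

We call a family $F(\epsi,\zeta)\in\MM$ \emph{controlled} if $r$ and $\deg f$ are bounded and, for $\abs{\zeta}\le\epsi^{-1}$, each seminorm is at most $C(1+\abs{\zeta})^{C}$. The remainder of \eqref{taylor} after order $M$ is $\epsi^{M+1}F\E^{\I\eta\cdot u}$ with $F$ controlled.

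Thus $\LL^{\xi}$ has an expansion $\LL_{0}+\sum_{j\ge1}\epsi^{j}\LL^{\xi}_{j}$. Each $\LL^\xi_j$ acts continuously on the kernels, and acts on $f$ as a differential operator with coefficients polynomial in $u$ and $\xi$. We define the \emph{dressing map} and the \emph{dressed generator} as the formal power series
\begin{equation}\label{JG}
J^{\xi}f:=\big(1+\RR(\LL^{\xi}-\LL_{0})\big)^{-1}f=\sum_{j}\epsi^{j}J_{j}^{\xi}f,\qquad G^{\xi}f:=\Pi\LL^{\xi}J^{\xi}f=\sum_{j}\epsi^{j}G_{j}^{\xi}f .
\end{equation}
Their coefficients are again differential operators in $f$, polynomial in $u$ and $\xi$. In particular they are determined by their action on $\PP$. We omit the index $\xi$ when $\xi=0$. Only finite truncations of these series will be evaluated on states.

\begin{lemma}\label{lemmaJ}
One has $\Pi J^{\xi}f=f$, $\ J^{\xi}f=f+\Or(\epsi^{2})$, and
\begin{equation}\label{intertwining}
\LL^{\xi}J^{\xi}f=G^{\xi}f .
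\end{equation}
If $F\in\MM[[\epsi]]$ and $\LL F=\Or(\epsi^{j})$, then
\begin{equation}\label{stability}
J\Pi F=F-\RR\LL F+\Or(\epsi^{j+1}),\qquad G\Pi F=\Pi\LL F+\Or(\epsi^{j+1}).
\end{equation}
\end{lemma}

\begin{proof}
Apply $\Pi$ and $\LL_{0}$ to the identity $J^{\xi}f=f-\RR(\LL^{\xi}-\LL_{0})J^{\xi}f$. This gives the first claim and \eqref{intertwining}. The second claim holds because $\LL^{\xi}f=\Or(\epsi^{2})$, by \eqref{hone} and \eqref{taylor}.

The element $N:=J\Pi F-F$ satisfies $\Pi N=0$ and $\LL N=G\Pi F-\LL F$. Applying $\RR$ gives $(1+\RR\LL')N=-\RR\LL F$, which is the first formula in \eqref{stability}. Applying $\Pi$ gives $G\Pi F-\Pi\LL F=\Pi\LL'N=\Or(\epsi^{j+1})$.
\end{proof}

\section{The dressed generator}\label{generator}

\begin{theorem}\label{thmgenerator}
With $D$ and $\gamma$ given by \eqref{coefficients},
\[
G^{\xi}=\epsi^{6}\big(D\Delta_{u}-\gamma u\cdot\nabla_{u}+\I\xi\cdot u\big)+\Or(\epsi^{8}).
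\]
\end{theorem}

We do not evaluate six orders of \eqref{JG}. We compute only the noise, and deduce the drift from symmetry and from thermal equilibrium. The noise comes from the ponderomotive force
\[
\Xi_{i}:=-\tfrac12e^{2}\,\partial_{i}(A^{2}),\qquad \Xi_{i}(t):=\E^{t\LL_{0}}\Xi_{i},\qquad \Pi\,\Xi_{i}=0 .
\]

\begin{lemma}\label{localdressing}
There are local operators $\tilde u_{i}=u_{i}+\Or(\epsi^{2})$ and $\tilde\sigma_{i}=\sigma_{i}+\Or(\epsi^{2})$, polynomial in $\epsi$, such that
\[
\LL\tilde u_{i}=\epsi^{3}\Xi_{i}+\Or(\epsi^{4}),\qquad \LL\tilde\sigma_{i}=\Or(\epsi^{4}).
\]
Moreover,
\begin{equation}\label{greenkubo}
\int_{\R}dt\;\Pi\big(\Xi_{i}(t)\,\Xi_{j}\big)=2D\delta_{ij}.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{hone} we get
\[
\LL u_{i}=\epsi^{2}e\,(\partial_{i}A_{j})u_{j}+\epsi^{3}\Xi_{i}+\tfrac12\epsi^{3}e\,\sigma\cdot\partial_{i}B,\qquad \LL\sigma=\epsi^{2}e\,\sigma\times B,
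\]
and
\[
\LL\phi(h)=\LL_{0}\phi(h)+\epsi\big(\partial_{l}\phi(h)-\I e[A_{l},\phi(h)]\big)u_{l}+\Or(\epsi^{2}).
\]
By \eqref{fieldrules}, $\LL_{0}\phi(n_{l}h)=-\partial_{l}\phi(h)$. Also $[A_{l},\phi(n_{i}h_{j})]=0$, because the integrand is odd in $n$. Therefore
\[
C_{ij}:=\phi(n_{i}h_{j})+\epsi\,\phi(n_{l}n_{i}h_{j})\,u_{l}\qquad\text{satisfies}\qquad \LL C_{ij}=-\partial_{i}A_{j}+\Or(\epsi^{2}).
\]
Let $C^{B}:=(C_{23}-C_{32},\,C_{31}-C_{13},\,C_{12}-C_{21})$, so that $\LL C^{B}=-B+\Or(\epsi^{2})$. The required operators are
\[
\tilde u_{i}:=u_{i}+\epsi^{2}e\,C_{ij}u_{j}+\tfrac12\epsi^{3}e\,\sigma\cdot\partial_{i}C^{B},\qquad \tilde\sigma:=\sigma+\epsi^{2}e\,\sigma\times C^{B}.
\]

By Wick's theorem and \eqref{covariance}, the left side of \eqref{greenkubo} equals
\[
\pi e^{4}\int_{\R}d\omega\,\omega^{2}S(\omega)S(-\omega)\int dn\,dn'\,\big(1+(n\cdot n')^{2}\big)(n-n')_{i}(n-n')_{j}.
\]
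The angular integral is $\frac{128}{9}\pi^{2}\delta_{ij}$, and $S(\omega)S(-\omega)=\omega^{2}\hat\varphi(\omega)^{4}/\big(16\sinh^{2}(\beta\omega/2)\big)$. This gives $2D\delta_{ij}$.
\end{proof}

The next lemma expresses the stationarity of the Gibbs state. It is proved in appendix \ref{appendix}. Put
\[
\mu_{0}(F):=\int_{\R^{3}}du\;\E^{-\beta\abs{u}^{2}/2}\,\tr\,(\Pi F)(u).
\]

\begin{lemma}\label{kms}
Suppose that $\E^{\tau\omega}h_{j}\in\TT$ for all real $\tau$. Then there is a $\C[[\epsi]]$-linear functional $\mu=\mu_{0}+\Or(\epsi)$ on $\MM[[\epsi]]$ with $\mu\circ\LL=0$.
\end{lemma}

\begin{proof}[Proof of theorem \ref{thmgenerator}]
Let first $\xi=0$. For fixed $j$ and $f\in\PP$, the coefficients of $G_{j}f$ depend continuously on $h_{1},h_{2},h_{3}\in\TT$, by the proof of lemma \ref{forms}. So does $D$. The convolution of $\varphi$ with a narrow Gaussian satisfies \eqref{formfactor} and the hypothesis of lemma \ref{kms}, and the corresponding test functions converge in $\TT$. We may therefore assume that hypothesis.

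We determine $G_{j}$, $j\le6$, by induction. Suppose that $G=\Or(\epsi^{j})$.

\emph{Step 1: $G_{j}-\delta_{j6}D\Delta_{u}$ is a derivation of $\PP$.} Let $y$ be one of the generators $u_{i},\sigma_{i}$, and let $\tilde y$ be its local dressing. Write $\LL\tilde y=\epsi^{3}\Xi_{y}+\Or(\epsi^{4})$, where $\Xi_{u_{i}}=\Xi_{i}$ and $\Xi_{\sigma_{i}}=0$. By lemma \ref{lemmaJ},
\[
J\Pi\tilde y=\tilde y+\epsi^{3}Y_{y},\qquad Y_{y}=\int_{0}^{\infty}dt\;\Xi_{y}(t)+\Or(\epsi),
\]
and
\[
\LL(\tilde y+\epsi^{3}Y_{y})=G\Pi\tilde y=\epsi^{j}G_{j}y+\Or(\epsi^{j+1}).
\]
For a word $f=y_{1}\cdots y_{r}$ in the generators, define
\[
F:=\tilde y_{1}\cdots\tilde y_{r}+\epsi^{3}\sum_{a}\tilde y_{1}\cdots Y_{y_{a}}\cdots\tilde y_{r}.
\]
Each product has at most one nonlocal factor, and $\Pi F=f+\Or(\epsi)$. The Leibniz rule gives
\[
\LL F=\sum_{a}\tilde y_{1}\cdots(G\Pi\tilde y_{a})\cdots\tilde y_{r}+\epsi^{3}\sum_{a\ne a'}\tilde y_{1}\cdots Y_{y_{a}}\cdots(\LL\tilde y_{a'})\cdots\tilde y_{r},
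\]
where each factor keeps its original position. The first term is $\Or(\epsi^{j})$ and the second is $\Or(\epsi^{6})$. To leading order in $\epsi$, the fields commute with $\PP$. By \eqref{greenkubo},
\[
\Pi\big(Y_{u_{i}}\Xi_{l}+\Xi_{i}Y_{u_{l}}\big)=2D\delta_{il}+\Or(\epsi).
\]
Hence $\Pi$ maps the second term to $\epsi^{6}D\Delta_{u}f+\Or(\epsi^{7})$. The second formula in \eqref{stability} now yields
\[
G_{j}f=\sum_{a}y_{1}\cdots(G_{j}y_{a})\cdots y_{r}+\delta_{j6}D\Delta_{u}f,
\]
which is the claim.

\emph{Step 2: symmetry.} A derivation of $\PP$ preserves the center $\C[u]$, and a $\C[u]$-linear derivation of a matrix algebra over $\C[u]$ is inner. So there are unique polynomial vector fields $g$ and $g'$ with
\[
G_{j}-\delta_{j6}D\Delta_{u}=g(u)\cdot\nabla_{u}+[g'(u)\cdot\sigma,\,\cdot\,].
\]
The group $O(3)$ acts on $\MM$, with $u$, $n$ and $A$ transforming as vectors and $\sigma$ as an axial vector. This action commutes with $\LL$, $\Pi$ and $\RR$. Rotation covariance forces each of $g$ and $g'$ to be $u$ times a polynomial in $\abs{u}^{2}$. Space inversion forces $g'$ to be even, so $g'=0$.

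\emph{Step 3: equilibrium.} By \eqref{intertwining} and lemma \ref{kms}, $\mu(Gf)=0$. The lowest order of this identity is $\mu_{0}(G_{j}f)=0$. After an integration by parts it reads, for scalar polynomials $f$,
\[
\int du\;\E^{-\beta\abs{u}^{2}/2}\,\big(g(u)+\delta_{j6}\beta Du\big)\cdot\nabla f(u)=0 .
\]
The vector field in brackets is radial, so it is the gradient of a polynomial. Taking for $f$ the complex conjugate of this polynomial shows that the field vanishes. Thus $G_{j}=0$ for $j<6$, and $G_{6}=D\Delta_{u}-\gamma u\cdot\nabla_{u}$.

\emph{Step 4: the remaining terms.} By \eqref{twisted}, $J^{\xi}=J+\Or(\epsi^{6})$. Since $\Pi\LL=\Or(\epsi)$, we get $G^{\xi}=G+\I\epsi^{6}\xi\cdot u+\Or(\epsi^{7})$. The formulas defining $\LL^{\xi}$ are invariant under $(\epsi,u,\xi)\mapsto(-\epsi,-u,-\xi)$ with the fields left unchanged. They are also invariant under space inversion, which reverses $u$ and $\xi$ but not $\epsi$. The composition of these two symmetries shows that $G^{\xi}$ is even in $\epsi$. Hence $G_{7}^{\xi}=0$.
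\end{proof}

We now dress the operators $E(\zeta)$. For long times it is essential that the main error be quadratic in $\zeta$, since a linear error would act as a spurious drift.

\begin{corollary}\label{weyl}
For every $M$ there is $F(\zeta)=(1+\epsi^{2}B_{1})E(\zeta)$, with $B_{1}\in\MM$ polynomial in $(\epsi,\zeta)$, such that
\[
\epsi^{-6}\LL F(\zeta)=\Big(\I\xi\cdot u-\I\gamma\eta\cdot u-D\abs{\eta}^{2}+\epsi^{2}\abs{\zeta}^{2}B_{2}+\epsi^{M}B_{3}\Big)E(\zeta),
\]
where $B_{2}$ and $B_{3}$ are controlled.
\end{corollary}

\begin{proof}
Truncate $J^{\xi}$ and $G^{\xi}$ after order $M+6$. By theorem \ref{thmgenerator}, for $f\in\PP$,
\[
\epsi^{-6}G^{\xi}(f\E^{\I\eta\cdot u})=\big(\KK^{\zeta}f+\epsi^{2}T^{\zeta}f\big)\E^{\I\eta\cdot u}.
\]
Here $\KK^{\zeta}:=D(\nabla_{u}+\I\eta)^{2}-\gamma u\cdot(\nabla_{u}+\I\eta)+\I\xi\cdot u$, and $T^{\zeta}$ is an operator on $\PP$ which is polynomial in $(\epsi,\zeta)$.

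Since $G1=0$, we have $T^{\zeta}1=\zeta\cdot r+\Or(\abs{\zeta}^{2})$ with $r\in\PP^{6}$. By space inversion, $r$ is odd in $u$ and $T^{0}$ preserves odd polynomials. On odd polynomials $\KK^{0}$ is invertible, because the Hermite polynomials of degree $l$ are eigenfunctions with eigenvalue $-l\gamma$. A finite Neumann series therefore gives $\chi\in\PP^{6}$, polynomial in $\epsi$, with
\[
(\KK^{0}+\epsi^{2}T^{0})\chi=-r+\Or(\epsi^{M}).
\]
It follows that, as an identity between polynomials,
\[
(\KK^{\zeta}+\epsi^{2}T^{\zeta})(1+\epsi^{2}\zeta\cdot\chi)=\KK^{\zeta}1+\Or(\epsi^{2}\abs{\zeta}^{2})+\Or(\epsi^{M}).
\]
Put $F(\zeta):=J^{\xi}\big((1+\epsi^{2}\zeta\cdot\chi)\E^{\I\eta\cdot u}\big)\E^{\I\xi\cdot X}$. The truncated series satisfy \eqref{intertwining} up to $\epsi^{M+7}$ times a controlled remainder, and the claim follows.
\end{proof}

\section{The stopped dynamics}\label{stopped}

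To use corollary \ref{weyl} we need bounds in $\HH_{d}$ for very long times. By \eqref{decay} they are plausible as long as the particle is slow. A superluminal particle, however, could overtake the outgoing radiation. For a classical system one would introduce a stopping time. We use instead the absorbing potential
\[
Q:=(\epsi^{\delta}\Lambda)^{K},
\]
and show afterwards that it absorbs almost nothing. Here
\[
p:=21,\qquad q:=7p,\qquad \delta:=\frac{1}{4q+4},
\]
and $K$ is any integer with $\delta K\ge8$. In this section $t$ is the microscopic time.

\begin{lemma}\label{existence}
For $\Psi\in\HH_{\infty}$, the equation $\dot\Psi_{t}=-(\I L+Q)\Psi_{t}$, $\Psi_{0}=\Psi$, has a unique solution $\Psi_{t}=S_{t}\Psi$, $t\geq0$, in the interaction picture, with $\E^{\I t\Lf}\Psi_{t}$ continuously differentiable in $\HH_{\infty}$. It satisfies $\norm{S_{t}\Psi}\le\norm{\Psi}$ and
\begin{equation}\label{duhamel}
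\norm{\E^{-\I tL}\Psi-S_{t}\Psi}\le\int_{0}^{t}dt'\,\norm{QS_{t'}\Psi}.
\end{equation}
If $F\in\MM E(\zeta)$, or if $F$ is a polynomial in $u$ and $\rho^{2}$, then
\begin{equation}\label{heisenberg}
\frac{d}{dt}\av{S_{t}\Phi,FS_{t}\Psi}=\av{S_{t}\Phi,(\LL_{V}F-QF-FQ)S_{t}\Psi},\qquad \LL_{V}:=\LL+\I[V(X),\,\cdot\,].
\end{equation}
\end{lemma}

\begin{proof}
In this proof $\epsi$ is fixed, and constants may depend on it. The equation for $\E^{\I t\Lf}\Psi_{t}$ has the generator $-T(t)$, where
\[
T(t):=\E^{\I t\Lf}(\I H_{1}+\I V+Q)\E^{-\I t\Lf}.
\]
By lemma \ref{scale}, $T(t):\HH_{d+K}\to\HH_{d-K}$ is bounded and strongly continuous in $t$. By \eqref{decay} and point 2 of that lemma,
\[
\re\av{\Lambda^{d}\Psi,T(t)\Psi}\ge c\norm{\Psi}_{d+K}^{2}-C\norm{\Psi}_{d}^{2},
\]
locally uniformly in $t$. These are the hypotheses of Lions' theorem on parabolic equations (\cite{LiMa}, chapter 3) for the triple $\HH_{d+K}\subset\HH_{d}\subset\HH_{d-K}$. It gives a unique solution which is continuous in $\HH_{d}$ and locally square integrable in $\HH_{d+K}$. As $d\geq0$ is arbitrary, the stated regularity follows, and so does the decrease of the norm.

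The convolution of $\Psi_t$ with a mollifier in time solves the same equation and is differentiable. It therefore lies in $D(\Lf)\cap\HH_{\infty}$, and Duhamel's formula applies to it. Removing the mollifier gives \eqref{duhamel}. Finally, \eqref{heisenberg} follows by differentiating in the interaction picture, using lemma \ref{forms} or \eqref{decay}.
\end{proof}

\begin{theorem}\label{apriori}
For every $d$ there is $d'$ such that, for small $\epsi$ and all $t\ge0$,
\[
\norm{S_{t}\Psi}_{d}\le C\norm{\Psi}_{d'},\qquad \norm{\E^{-\I tL}\Psi-S_{t}\Psi}\le C\,t\,\epsi^{\delta K}\norm{\Psi}_{d'} .
\]
\end{theorem}

\begin{proof}
The second bound follows from the first and \eqref{duhamel}. For the first, let $\norm{\Psi}_{d'}=1$, where $d'$ exceeds the finitely many indices used below. Write $\av{F}:=\av{S_{t}\Psi,FS_{t}\Psi}$ and $m_{j}:=\av{\Lambda^{j}}$, so that $m_{0}\le1$. Fix an integer $k\ge K$.

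\emph{Step 1: the momentum.} Let $F_{k}$ be the real part of the form $\sum_{j\le6}\epsi^{j}J_{j}\abs{u}^{2k}$. By lemma \ref{lemmaJ} and theorem \ref{thmgenerator},
\[
F_{k}=\abs{u}^{2k}+\epsi^{2}F',\qquad \LL F_{k}=2k\epsi^{6}\big(-\gamma\abs{u}^{2k}+(2k+1)D\abs{u}^{2k-2}\big)+\epsi^{7}F''.
\]
The forms $F'$ and $F''$ arise from at most seven applications of $\LL'$. They contain at most $14$ fields and have degree at most $2k+14$ in $u$. Since $k\ge K$, \eqref{formbound} gives
\begin{equation}\label{corrector}
\abs{\av{F'}}+\abs{\av{F''}}\le Cm_{k+p},\qquad \abs{\av{\Lambda^{K}F'}}\le Cm_{k+K+p}.
\end{equation}
The loss $p$ does not depend on $k$ or $K$, and the argument rests on this fact. A commutator with $V(X)$ removes a factor $u_{i}$ and gains a factor $\epsi^{6}$. Therefore
\begin{equation}\label{A}
\av{\LL_{V}F_{k}}\le-\gamma\epsi^{6}\av{\abs{u}^{2k}}+C\epsi^{6}+C\epsi^{7}m_{k+p}.
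\end{equation}

\emph{Step 2: the photon number.} By \eqref{decay},
\[
\LL_{0}\rho^{2k}=-2\kappa k(\rho^{2k}-\rho^{2k-2})\le-2\kappa\rho^{2k}+C .
\]
The commutator $[b^{\sharp}(f),\rho^{2k}]$ is a sum of terms $b^{\sharp}(f')\rho^{2l}$ with $f'\in\TT_{+}$ and $l<k$. By lemma \ref{scale}, $\rho^{-k}[b^{\sharp}(f),\rho^{2k}]\rho^{-k}$ is bounded, and $\norm{\rho^{-k}[v_{i},\rho^{2k}]\rho^{-k}}\le C\epsi$. With $\Phi:=\rho^{k}S_{t}\Psi$ we also have $\norm{\rho^{k}v_{i}S_{t}\Psi}\le C\norm{\Phi}_{1}$. Hence
\[
\abs{\av{[H_{1},\rho^{2k}]}}\le C\epsi\av{\Phi,\Lambda\Phi}\le\kappa\norm{\Phi}^{2}+C\epsi^{7}\av{\Phi,\Lambda^{7}\Phi}.
\]
Since $V$ commutes with $\rho$, we obtain
\begin{equation}\label{B}
\av{\LL_{V}\rho^{2k}}\le-\kappa\av{\rho^{2k}}+C+C\epsi^{7}m_{k+p}.
\end{equation}

\emph{Step 3: a Lyapunov function.} Put
\[
\mathcal V:=F_{k}+\rho^{2k}+\epsi^{7}\Lambda^{k+q}.
\]
The inequality $\epsi\Lambda^{p}\le1+(\epsi\Lambda^{p})^{7}$ gives
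\begin{equation}\label{young}
\epsi^{2}m_{j+p}\le\epsi\,(m_{j}+\epsi^{7}m_{j+q})\qquad\text{for all } j .
\end{equation}
By \eqref{corrector}, \eqref{young} and point 1 of lemma \ref{scale}, $\av{\mathcal V}$ is comparable to $m_{k}+\epsi^{7}m_{k+q}$. In the same way, using point 2 of that lemma,
\[
\av{Q\mathcal V+\mathcal VQ}\ge c\,\epsi^{\delta K}\big(m_{k+K}+\epsi^{7}m_{k+K+q}\big)-C .
\]
Lemma \ref{scale} and \eqref{decay} also give $\abs{\av{\LL_{V}\Lambda^{j}}}\le Cm_{j+1}$. Combining this with \eqref{heisenberg}, \eqref{A} and \eqref{B}, we find
\begin{equation}\label{lyapunov}
\frac{d}{dt}\av{\mathcal V}\le-c\,\epsi^{6}m_{k}-c\,\epsi^{\delta K+7}m_{k+K+q}+C\epsi^{7}m_{k+q+1}+C .
\end{equation}
For small $\epsi$ and all $\lambda\ge1$,
\[
(C+1)\,\epsi^{7}\lambda^{k+q+1}\le\tfrac c2\,\epsi^{6}\lambda^{k}+c\,\epsi^{\delta K+7}\lambda^{k+K+q}.
\]
Indeed, if $\lambda\le\epsi^{-2\delta}$, then $\epsi\lambda^{q+1}\le\epsi^{1/2}$ and the first term on the right suffices. If $\lambda\ge\epsi^{-2\delta}$, then $(\epsi^{\delta}\lambda)^{K}\ge\lambda^{K/2}\ge\epsi^{-2\delta}\lambda$ and the second term suffices. By the spectral theorem, \eqref{lyapunov} implies
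\[
\frac{d}{dt}\av{\mathcal V}\le-c\,\epsi^{6}\av{\mathcal V}+C .
\]
Consequently $m_{k}\le C\epsi^{-6}$ for all $t\ge0$.

\emph{Step 4: removal of the factor $\epsi^{-6}$.} Let $j:=k+K+p$. Step 3, applied with $12j$ in place of $k$, and H\"older's inequality give $m_{j}\le m_{12j}^{1/12}\le C\epsi^{-1/2}$. Insert this in \eqref{corrector}, \eqref{A} and \eqref{B}. For $F=F_k$ and $F=\rho^{2k}$, the terms with $Q$ in \eqref{heisenberg} are at most $C\epsi^{\delta K}m_{j}\le C\epsi^{7}$. We obtain $\abs{\av{F_{k}}-\av{\abs{u}^{2k}}}\le C$ and
\[
\frac{d}{dt}\av{F_{k}}\le-\gamma\epsi^{6}\av{F_{k}}+C\epsi^{6},\qquad \frac{d}{dt}\av{\rho^{2k}}\le-\kappa\av{\rho^{2k}}+C .
\]
So $\av{\abs{u}^{2k}}$ and $\av{\rho^{2k}}$ are bounded uniformly in $t$ and $\epsi$. By lemma \ref{scale} the same holds for $m_{k}$, and $k$ is arbitrarily large.
\end{proof}

\section{The effective dynamics}\label{effective}

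From now on $t$ is the macroscopic time, and $\Psi_{t}:=S_{t/\epsi^{6}}\Psi$. Since $\rho=1$ on the vacuum sector, \eqref{initial} says that $\psi^{\epsi}\otimes\Omega$ is bounded in every $\HH_{d}$. The constants in theorems \ref{kramers} and \ref{process} depend on $\psi^\epsi$ only through finitely many of these bounds.

\begin{theorem}\label{kramers}
\emph{(Langevin dynamics in an external potential)} Let $f$ be a Schwartz function and let $t_{0}<\infty$. For small $\epsi$ and $0\le t\le t_{0}$,
\[
\big|\av{\Psi(t),\mathrm{Op}(f)\Psi(t)}-\mathbb{E}f(Z_{t})\big|\le C\epsi^{2}.
\]
\end{theorem}

\begin{proof}
Let $\Psi:=\psi^{\epsi}\otimes\Omega$. By theorem \ref{apriori} we may replace $\Psi(t)$ by $\Psi_{t}$, which is bounded in every $\HH_{d}$.

The function $f_{t}(z):=\mathbb{E}[f(Z_{t})\,|\,Z_{0}=z]$ solves the backward Kramers equation
\begin{equation}\label{backward}
\partial_{t}f_{t}=\big(u\cdot\nabla_{X}-\gamma u\cdot\nabla_{u}+D\Delta_{u}-\nabla V\cdot\nabla_{u}\big)f_{t}.
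\end{equation}
For $t\leq t_0$ it stays bounded in the Schwartz space. Indeed, the derivatives of the flow $z\mapsto Z_{t}$ are bounded, and $Z_{t}$ is an invertible linear function of $z$ plus a bounded and a Gaussian term.

Take $F(\zeta)$ from corollary \ref{weyl}, with $M=2$. We have
\[
\I[V(X),E(\zeta)]=\I E(\zeta)\big(V(X-\epsi^{6}\eta)-V(X)\big)=-\I\epsi^{6}E(\zeta)\,\eta\cdot\nabla V(X)+\Or(\epsi^{12}\abs{\eta}^{2}),
\]
and the form $[V(X),B_{1}]$ is of order $\epsi^{6}$. For $\abs{\zeta}\le\epsi^{-1}$, \eqref{heisenberg} and \eqref{formbound} therefore give
\begin{multline*}
\frac{d}{dt}\av{\Psi_{t},F(\zeta)\Psi_{t}}=\av{\Psi_{t},(\I\xi\cdot u-\I\gamma\eta\cdot u-D\abs{\eta}^{2})E(\zeta)\Psi_{t}}\\
-\I\av{\Psi_{t},E(\zeta)\,\eta\cdot\nabla V(X)\Psi_{t}}+\Or\big(\epsi^{2}(1+\abs{\zeta})^{C}\big).
\end{multline*}
Define
\[
I(\tau):=\int_{\abs{\zeta}\le1/\epsi}d\zeta\;\tilde f_{t-\tau}(\zeta)\,\av{\Psi_{\tau},F(\zeta)\Psi_{\tau}} .
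\]
With our ordering, $u\,\mathrm{Op}(g)=\mathrm{Op}(ug)$ and $\mathrm{Op}(g)\nabla V(X)=\mathrm{Op}(g\nabla V)$. The restriction on $\zeta$ changes the leading terms by $\Or(\epsi^{\infty})$. By \eqref{backward} these terms cancel in $I'(\tau)$, so $I'(\tau)=\Or(\epsi^{2})$. Finally, $I(t)=\av{\Psi_{t},\mathrm{Op}(f)\Psi_{t}}+\Or(\epsi^{2})$, and \eqref{husimi} gives $I(0)=\mathbb{E}f_{t}(Z_{0})+\Or(\epsi^{2})$.
\end{proof}

For the rest of this section $V=0$. Given $\zeta=(\xi,\eta)$, put
\[
\eta_{t}:=\E^{-\gamma t}\eta+\gamma^{-1}(1-\E^{-\gamma t})\xi,\qquad \zeta_{t}:=(\xi,\eta_{t}),\qquad \theta_{t}:=D\int_{0}^{t}d\tau\,\abs{\eta_{\tau}}^{2}.
\]
The transition law of \eqref{langevin} is then given by
\begin{equation}\label{mehler}
\mathbb{E}\big[\E^{\I\zeta\cdot Z_{t}}\,\big|\,Z_{0}\big]=\E^{-\theta_{t}}\E^{\I\zeta_{t}\cdot Z_{0}}.
\end{equation}
The next proposition is the quantum counterpart of this formula.

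\begin{proposition}\label{onestep}
Let $\nu\in\mathbb N$, $R<\infty$ and $\delta K\ge\nu+8$. There is $d$ such that, for $\Phi,\Psi\in\HH_{\infty}$, $\abs{\zeta}\le R$ and $0\le t\le\epsi^{-\nu}$,
\[
\big|\av{\Phi_{t},E(\zeta)\Psi_{t}}-\E^{-\theta_{t}}\av{\Phi,E(\zeta_{t})\Psi}\big|\le C\epsi^{2}\norm{\Phi}_{d}\norm{\Psi}_{d}.
\]
\end{proposition}

\begin{proof}
Let $\norm{\Phi}_{d}=\norm{\Psi}_{d}=1$, with $d$ large. Take $F$ from corollary \ref{weyl}, with $M=\nu+2$, and put
\[
I(\tau):=\E^{-\theta_{\tau}}\av{\Phi_{t-\tau},F(\zeta_{\tau})\Psi_{t-\tau}} .
\]
The parameter $\zeta_{\tau}$ stays bounded. By theorem \ref{apriori}, $I(0)$ and $I(t)$ differ by $\Or(\epsi^{2})$ from the two terms in the statement.

We differentiate, using \eqref{heisenberg}, $\dot\eta_{\tau}=\xi-\gamma\eta_{\tau}$, and
\[
\nabla_{\eta}F(\zeta)=\big(\I u+\epsi^{2}(\nabla_{\eta}B_{1}+\I B_{1}u)\big)E(\zeta).
\]
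The leading terms cancel. The terms with $Q$ are $\Or(\epsi^{\delta K-6})$. What remains is
\[
\abs{I'(\tau)}\le C\epsi^{2}\E^{-\theta_{\tau}}\big(\abs{\xi}^{2}+\abs{\eta_{\tau}}^{2}+\abs{\dot\eta_{\tau}}\big)+C\epsi^{\nu+2}.
\]
Now $\abs{\dot\eta_{\tau}}\le C\E^{-\gamma\tau}$ and $\abs{\xi}^{2}\le2\gamma^{2}\abs{\eta_{\tau}}^{2}+2\abs{\dot\eta_{\tau}}^{2}$. Moreover,
\[
\int_{0}^{\infty}d\tau\;\E^{-\theta_{\tau}}D\abs{\eta_{\tau}}^{2}\le1 .
\]
Hence $\int_{0}^{t}d\tau\,\abs{I'(\tau)}\le C\epsi^{2}$.
\end{proof}

\begin{theorem}\label{process}
\emph{(The Ornstein--Uhlenbeck process on all polynomial time scales)} Let $V=0$, $\Psi:=\psi^{\epsi}\otimes\Omega$, and $E_{t}(\zeta):=\E^{\I tL/\epsi^{6}}E(\zeta)\E^{-\I tL/\epsi^{6}}$. Fix $\ell,\nu\in\mathbb N$ and $R<\infty$. For small $\epsi$, all $0\le t_{1}\le\dots\le t_{\ell}\le\epsi^{-\nu}$ and all $\abs{\zeta^{j}},\abs{\tilde\zeta^{j}}\le R$,
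\begin{multline*}
\Big|\big\langle E_{t_{\ell}}(\tilde\zeta^{\ell})\cdots E_{t_{1}}(\tilde\zeta^{1})\Psi,\;E_{t_{\ell}}(\zeta^{\ell})\cdots E_{t_{1}}(\zeta^{1})\Psi\big\rangle\\
-\mathbb{E}\exp\Big(\I\sum_{j=1}^{\ell}(\zeta^{j}-\tilde\zeta^{j})\cdot Z_{t_{j}}\Big)\Big|\le C\epsi^{2}.
\end{multline*}
\end{theorem}

\begin{proof}
Choose $K$ with $\delta K\ge\nu+8$, and put $t_{0}:=0$. In both vectors replace the factors $\E^{-\I(t_{j}-t_{j-1})L/\epsi^{6}}$ by $S_{(t_{j}-t_{j-1})/\epsi^{6}}$, beginning with $j=1$. By theorem \ref{apriori} and lemma \ref{scale}, the intermediate vectors are bounded in any given $\HH_{d}$, and each replacement costs $\Or(\epsi^{2})$.

For bounded parameters,
\[
E(\tilde\zeta)^{*}E(\zeta')E(\zeta)=(1+\Or(\epsi^{6}))\,E(\zeta'+\zeta-\tilde\zeta).
\]
Starting from the last time, we apply this identity and proposition \ref{onestep} alternately, and we finish with \eqref{husimi}. Each step costs $\Or(\epsi^{2})$. By the Markov property and \eqref{mehler}, the same recursion computes the expectation in the statement.
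\end{proof}

\begin{corollary}\label{brownian}
\emph{(Thermalization and Brownian motion)} Let $V=0$, and let the distributions of $X$ in the states $\psi^{\epsi}$ be tight. Let $\lambda=\lambda(\epsi)\to\infty$ with $\lambda\le\epsi^{-\nu}$ for some $\nu$. Then, for $t>0$,
\[
\lim_{\epsi\to0}\big\langle\Psi(\lambda t),\,\E^{\I\eta\cdot u}\E^{\I\xi\cdot X/\sqrt{\lambda}}\,\Psi(\lambda t)\big\rangle=\exp\Big(-\frac{\abs{\eta}^{2}}{2\beta}-\frac{t\abs{\xi}^{2}}{\beta\gamma}\Big).
\]
The time ordered correlations of the operators $\E^{\I\xi^{j}\cdot X/\sqrt\lambda}$ at the times $\lambda t_{j}$ converge to those of a Brownian motion with diffusion constant $(\beta\gamma)^{-1}$.
\end{corollary}

\begin{proof}
By theorem \ref{process}, with $\nu+1$ in place of $\nu$, it suffices to prove these statements for the process $Z$. Its initial distributions are tight. For $\zeta=(\lambda^{-1/2}\xi,\eta)$ we have
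\[
\zeta_{\lambda t}\to0,\qquad \theta_{\lambda t}\to\frac{D\abs{\eta}^{2}}{2\gamma}+\frac{Dt\abs{\xi}^{2}}{\gamma^{2}} .
\]
Since $\gamma=\beta D$, \eqref{mehler} gives the first claim. The second follows from
\[
X_{t}=X_{0}+\gamma^{-1}(U_{0}-U_{t})+\gamma^{-1}\sqrt{2D}\,\mathsf B_{t},
\]
the tightness of $U_{t}$, and Brownian scaling.
\end{proof}

\begin{remark}
The proofs use only that the initial vector is bounded in every $\HH_{d}$. They apply unchanged to such vectors in which the particle is correlated with the field, with $Z_0$ distributed according to the reduced state of the particle.
\end{remark}

\appendix
\section{The invariant functional}\label{appendix}

We prove lemma \ref{kms}. The functional $\mu$ is the trace per unit volume of $\E^{-\beta H}F$, defined by the usual perturbation series for KMS states (\cite{BrRo}, section 5.4). Only a formal power series in $\epsi$ is needed.

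Let $H_{0}:=\frac12\abs{u}^{2}+\Lf$. Let $\mathfrak A$ be the algebra generated by $\PP$ and those $\phi(h)$ for which $\E^{\tau\omega}h\in\TT$ for all real $\tau$. By hypothesis it contains $W$. On $\mathfrak A[[\epsi]]$ define the automorphisms
\[
\alpha_{\tau}:=\exp(\tau\,\mathrm{ad}\,\Lf)\,\exp\big(\tfrac{\tau}{2}\,\mathrm{ad}\,\abs{u}^{2}\big).
\]
The first factor maps $\phi(h)$ to $\phi(\E^{\tau\omega}h)$. The second is a power series in $\epsi$, because $\mathrm{ad}\,\abs{u}^{2}=\Or(\epsi)$.

We claim that, for $F\in\MM[[\epsi]]$ and $T\in\mathfrak A$,
\begin{equation}\label{freekms}
\mu_{0}([H_{0},F])=0,\qquad \mu_{0}(FT)=\mu_{0}(\alpha_{\beta}(T)F).
\end{equation}
The first identity holds because $\Pi[H_{0},F]=0$. It suffices to check the second when $T$ is a generator and, by density, when $F$ is local. For $T\in\PP$ it is the cyclicity of the matrix trace. For $T=\phi(h)$ only the terms $F=\phi(h')f(u)$ contribute. Put $k:=\epsi\omega n$. The two sides are then the expansions in $\epsi$ of
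\[
\int du\,dn\,d\omega\;\hat h'(-\omega,n)\cdot\hat h(\omega,n)\;\abs{\vartheta(\omega)}^{2}\,\E^{-\beta\abs{u}^{2}/2}\,\tr f(u-k)
\]
and
\[
\int du\,dn\,d\omega\;\hat h'(-\omega,n)\cdot\hat h(\omega,n)\;\E^{\beta\omega}\abs{\vartheta(-\omega)}^{2}\,\E^{-\beta\abs{u+k}^{2}/2}\,\tr f(u).
\]
They agree after a translation of $u$, because $\E^{\beta\omega}\abs{\vartheta(-\omega)}^{2}=\abs{\vartheta(\omega)}^{2}$.

Let $\Theta(\tau)$ be the Dyson series which solves
\[
\Theta'(\tau)=-\alpha_{\tau}(W)\Theta(\tau),\qquad\Theta(0)=1 .
\]
Since $W=\Or(\epsi)$, each coefficient is a finite sum of integrals of local operators over simplices. So $\Theta(\tau)$ acts on $\MM[[\epsi]]$ by left multiplication. The expression
\[
Y(\tau):=[H_{0},\Theta(\tau)]-\Theta(\tau)W+\alpha_{\tau}(W)\Theta(\tau)
\]
satisfies $Y'=-\alpha_{\tau}(W)Y$ and $Y(0)=0$. It therefore vanishes.

Put $\Theta:=\Theta(\beta)$ and $\mu(F):=\mu_{0}(\Theta F)$. Then $\mu=\mu_{0}+\Or(\epsi)$, and \eqref{freekms} gives
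\[
\mu([H_{0}+W,F])=\mu_{0}\Big(\big(-[H_{0},\Theta]+\Theta W-\alpha_{\beta}(W)\Theta\big)F\Big)=-\mu_{0}(Y(\beta)F)=0 .
\]
Since $\LL=\I[H_{0}+W,\,\cdot\,]$, this proves the lemma. \qed

\end{document}
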